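# The depth of the absolute integral closure of a Noetherian local domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the depth of $R^+$, in terms of étale cohomology, for every Noetherian local domain $R$ of residue characteristic $p$. In characteristic $p$ we deduce that $R^+$ is Cohen–Macaulay for a class of rings strictly larger than the quotients of Cohen–Macaulay rings. In mixed characteristic we extend Bhatt's theorem from excellent rings to formally equidimensional rings with complete intersection formal fibres. We also answer Bhatt's question whether his theorem extends to all quotients of Cohen–Macaulay rings. It does in dimension at most $3$, and it fails in every dimension at least $4$, even for normal Gorenstein domains.

## 1. Introduction

Fix a prime $p$. Unless stated otherwise, $(R,\mathfrak m)$ is a Noetherian local domain of dimension $d$ with $p\in\mathfrak m$. We write $\widehat R$ for its completion and $R^+$ for its absolute integral closure. The depth of a module over a local ring is the least degree of its nonzero local cohomology. We study two properties.

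* **(CM)** $\operatorname{depth}R^+_{\mathfrak p}=\operatorname{ht}\mathfrak p$ for every prime $\mathfrak p\ni p$.
* **(FV)** For every finite extension $R\subseteq R'\subseteq R^+$ there is a finite extension $R'\subseteq R''\subseteq R^+$ such that $H^i_{\mathfrak m}(R'/p)\to H^i_{\mathfrak m}(R''/p)$ is zero for all $i<\dim R/pR$.

By Theorem A below, (CM) forces $R$ to be catenary. It therefore implies that every system of parameters of $R/p^n$ is a regular sequence on $R^+/p^n$ [Bh, Cor. 2.8]. In characteristic $p$ this says that $R^+$ is a balanced big Cohen–Macaulay algebra.

### Previous results

In characteristic $p$, Hochster and Huneke [HH] proved (CM) for excellent rings. Huneke and Lyubeznik [HL] proved (FV) and (CM) for quotients of Gorenstein local rings. Quy [Q] extended both to quotients of Cohen–Macaulay local rings, which we call *CM quotients*. By Kawasaki [K, Cor. 1.2], these are exactly the universally catenary local rings with Cohen–Macaulay formal fibres.

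Bhatt [Bh] proved the corresponding results for excellent rings of mixed characteristic. Citing [Q], he asked whether (CM) holds for all CM quotients [Bh, Remark 1.6].

Some hypothesis is needed. See [Bh, Remark 1.6], Heitmann's examples recalled at the end of [Q], and the non-Cohen–Macaulay splinters of Loepp and Simpson [LS].

### New results

For $P\in\operatorname{Spec}\widehat R$, let $\widehat R_P^{\,sh}$ be the strict henselization at $P$, and put
$$e(P)=\inf\bigl\{i:\ H^i_{P}\bigl(\operatorname{Spec}(R^+\otimes_R\widehat R^{\,sh}_P)_{\text{ét}},\mathbb F_p\bigr)\ne0\bigr\}.$$
The supports are in the closed set defined by $P$.

**Theorem A.** For every Noetherian local domain $R$ of residue characteristic $p$,
$$\operatorname{depth}R^+=\min_{P\in\operatorname{Spec}\widehat R}\bigl(e(P)+\dim\widehat R/P\bigr).$$

Minimal primes have $e(P)=0$. So if $\operatorname{depth}R^+=d$, then $\widehat R$ is equidimensional, and hence $R$ is universally catenary [M, Thm. 31.6].

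A Noetherian $\mathbb F_p$-algebra is *weakly $F$-nilpotent* if each of its local rings $O$ satisfies $\operatorname{depth}O_{\rm perf}=\dim O$. Equivalently, Frobenius acts nilpotently on the local cohomology of $O$ below the dimension. Cohen–Macaulay rings have this property.

**Theorem B.** Suppose $R$ has characteristic $p$.

1. If $\operatorname{depth}R^+=d$, then (CM) holds, $\widehat R$ is equidimensional, and the generic formal fibre is weakly $F$-nilpotent.
2. If $\widehat R$ is equidimensional, the generic formal fibre is weakly $F$-nilpotent, and the other formal fibres are Cohen–Macaulay, then (CM) holds.
3. There are three-dimensional domains as in (2) that are not CM quotients.

**Theorem C.** Suppose $R$ has mixed characteristic.

1. If $\widehat R$ is equidimensional and the formal fibres of $R$ are locally complete intersections (lci), then (CM) holds.
2. If $R$ is a CM quotient, then $\operatorname{depth}R^+\ge\min(d,3)$. In particular (CM) holds if $d\le3$.
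3. For every $p$ and every $d\ge4$, there is a normal Gorenstein local domain of dimension $d$ and mixed characteristic $(0,p)$ with $\operatorname{depth}R^+=3$.

Part (1) covers all excellent local domains. It also covers all domains that are quotients of regular or complete intersection local rings, excellent or not. Parts (2) and (3) answer Bhatt's question in every dimension. Part (3) shows that even the theorem of [HL] fails in mixed characteristic.

**Theorem D.** (FV) holds if and only if (CM) holds and the formal fibres of $R/pR$ are Cohen–Macaulay. In particular:

* (FV) holds for the rings of Theorem C(1), and for CM quotients of dimension at most $3$.
* In characteristic $p$, (FV) holds if and only if $R$ is a CM quotient.

The "only if" in the last statement is the converse of the main theorem of [Q].

### Method and credits

We take the theorems of Hochster–Huneke and Bhatt for *complete* rings as input. From them we deduce that a functor from étale $\mathbb F_p$-sheaves to complexes of modules converts étale depth exactly into depth (Theorem 4.2). The functor is modelled on the Riemann–Hilbert functor of Bhatt and Lurie described in [Bh], but we construct it directly, without almost mathematics.

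For the link between Frobenius actions and perverse $\mathbb F_p$-sheaves in characteristic $p$, see [BBLSZ]. Lemma 3.1 follows the prismatic proof of André's flatness lemma [BS, §7] and is close to [BMP+, Thm. 4.25]. Lemma 7.1 is a relative form of the classical bound for the étale depth of complete intersections (SGA 2, XIV). Lemma 9.1 is a special case of the construction of Charters and Loepp [CL], which uses Heitmann's method.

## 2. Conventions and quoted results

Derived categories are stable $\infty$-categories, with cohomological indexing.

**Depth.** For a finitely generated ideal $I$ and a complex $M$, put $\operatorname{depth}_IM=\inf\{i:H^i_I(M)\ne0\}$, using the Čech complex. Derived $I$-completion does not change this number.

A module $M$ over a Noetherian local ring $(S,\mathfrak n)$ with $M\neq\mathfrak nM$ has depth at most $\dim S$. For a flat local map $S\to S'$ of Noetherian local rings and any $S$-module $M$, we have [I]
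$$\operatorname{depth}_{S'}(M\otimes_SS')=\operatorname{depth}_SM+\operatorname{depth}(S'/\mathfrak nS').\tag{2.1}$$
Perfection of $\mathbb F_p$-algebras is a colimit along Frobenius. So it does not decrease depth, and it preserves faithful flatness.

**Étale depth.** Let $S$ be any Noetherian local ring and let $\mathcal K\in D^+(\operatorname{Spec}(S)_{\text{ét}},\mathbb F_p)$. The *costalk* of $\mathcal K$ at a prime $P$ is $R\Gamma_P(\operatorname{Spec}S_P^{sh},\mathcal K)$. Let $e_P(\mathcal K)$ be its least nonzero degree, and put
$$\delta(\mathcal K)=\inf_P\bigl(e_P(\mathcal K)+\dim S/P\bigr).$$
For closed $Z$, each costalk of $R\underline\Gamma_Z\mathcal K$, and of the cone of $R\underline\Gamma_Z\mathcal K\to\mathcal K$, is either zero or the corresponding costalk of $\mathcal K$. So both complexes have $\delta\ge\delta(\mathcal K)$.

For an integral $S$-algebra $B$, let $\mathcal F_B$ be the direct image of the constant sheaf $\mathbb F_p$ on $\operatorname{Spec}B$. Its formation commutes with base change and filtered colimits. Thus $e(P)=e_P(\mathcal F_{R^+\otimes\widehat R})$.

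If $S$ is a domain, the local rings of $S^+$ are strictly henselian. Hence $\mathcal F_{S^+}=R\bar\eta_*\mathbb F_p$, where $\bar\eta$ is the geometric generic point. In particular, its costalks at nonzero primes vanish.

By the Fujiwara–Gabber theorem ([F]; see also [BM, §6]), the costalk of $\mathcal K$ at the closed point is unchanged by pullback to $\widehat S$. We call this *excision*. It gives
$$e(\mathfrak m\widehat R)=\infty\qquad\text{if }d>0.\tag{2.2}$$

**Other inputs.**

**(HB)** Complete Noetherian local domains of residue characteristic $p$ satisfy (CM) [HH], [Bh, Thm. 1.1].

**(P1)** Perfectoid rings are reduced, and are stable under $p$-completed tensor products over a perfectoid ring. The $p$-completion of a reduced quotient of an absolutely integrally closed domain is perfectoid. If an ideal $I$ of a perfectoid ring is generated by finitely many elements with compatible $p$-power roots, then the $I$-adic completion is perfectoid and agrees with the derived $I$-completion [ČS, §2.1, especially Prop. 2.1.11].

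**(P2)** Let $C$ be an algebra over a ring with perfectoid $p$-completion. Assume that $C$ is integral over that ring, or that Frobenius is surjective on $C/p$. Then there is an initial perfectoid $C$-algebra $C_{\rm perfd}$. Its formation commutes with filtered colimits up to $p$-completion. It satisfies arc descent, hence descent for finite closed covers [BS, Cor. 7.3, §8, Thm. 10.11].

**(P3)** We use quasisyntomic rings and covers as in [BMS, §4]. Perfectoid rings are quasisyntomic. Let $C$ be a quasisyntomic algebra over a perfectoid ring, with surjective Frobenius on $C/p$. Its prismatic cohomology is a prism $(\Delta,(\xi))$, independent of the perfectoid base, and
$$C_{\rm perfd}=(\operatorname{colim}_\varphi\Delta)^\wedge_{(p,\xi)}/\xi$$
[BS, §7]. The map $C\to\Delta/\xi$ is $p$-completely faithfully flat, because the Hodge–Tate filtration starts with $C$ and has $p$-completely flat graded pieces.

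## 3. A perfectoid base change

Let $k$ be a field of characteristic $p$ with Cohen ring $\Lambda$. Put $A=\Lambda[[t_1,\dots,t_n]]$, with maximal ideal $\mathfrak n$. Every complete Noetherian local ring of residue characteristic $p$ is a quotient of such a ring. Choose a local map $\Lambda\to W(\bar k)$, and put
$$A'=W(\bar k)[[t_1,\dots,t_n]],\qquad V=(A')^+.$$
Choose compatible $p$-power roots of $p,t_1,\dots,t_n$ in $V$. Let $A_j\subset V$ be obtained from $A'$ by adjoining the $p^j$-th roots. The $p$-completion $A_\infty$ of $\bigcup A_j$ is perfectoid.

The map $A\to A_\infty$ is a quasisyntomic cover. Indeed, it is $p$-completely faithfully flat, and $L_{A/\mathbb Z_p}$ and $L_{A_\infty/\mathbb Z_p}[-1]$ are $p$-completely flat.

Each $A_j$ is a complete regular local ring with absolute integral closure $V$. So (HB) implies that $V/p$ is faithfully flat over $A_j/p$ (see [Bh, §§2, 5]). Hence $V/p$ is faithfully flat over $A_\infty/p$.

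For an $A$-algebra $B$, put
$$E(B)=(B\otimes_AV)_{\rm perfd}$$
whenever (P2) applies. This depends only on the $p$-completion of $B$.

**Lemma 3.1.** Let $D$ be a quasisyntomic ring with an $A$-algebra structure. Assume that Frobenius is surjective on $(D\otimes_AA_\infty)/p$.

1. $\operatorname{depth}_{\mathfrak n}E(D)\ge\operatorname{depth}_{\mathfrak n}D$.
2. If $D$ is perfectoid, then $D\to E(D)$ is $p$-completely faithfully flat.

*Proof.* Put $C=D\widehat\otimes_AA_\infty$. This is a quasisyntomic cover of $D$ to which (P3) applies. By the universal properties, $E(D)=C_{\rm perfd}\widehat\otimes_{A_\infty}V^\wedge_p$, which is $p$-completely faithfully flat over $C_{\rm perfd}$. So it suffices to prove both statements for $C_{\rm perfd}$.

Let $(\Delta,(\xi))$ be the prism of $C$. The map $D\to\Delta/\xi$ is $p$-completely faithfully flat.

(1) Take $\xi=p-[p^\flat]\in A_{\inf}(A_\infty)$, and put $J=(p,[p^\flat],[t_1^\flat],\dots,[t_n^\flat])$. The nonzerodivisor $\xi$ lies in $J$, so
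$$\operatorname{depth}_J\Delta=\operatorname{depth}_{\mathfrak n}(\Delta/\xi)+1=\operatorname{depth}_{\mathfrak n}D+1.$$
The ideals $\varphi^j(J)$ all have the same radical. Hence $\operatorname{colim}_\varphi\Delta$ and its completion have $J$-depth at least $\operatorname{depth}_{\mathfrak n}D+1$. Now reduce modulo $\xi$.

(2) The Frobenius-equivariant map $A_{\inf}(D)\to\Delta$ is $(p,\xi)$-completely faithfully flat. Frobenius is a topological automorphism of $A_{\inf}(D)$, so the same holds for the map to the completed Frobenius colimit. Now reduce modulo $\xi$. ∎

## 4. Depth equals étale depth

Put $X=\operatorname{Spec}A$ and $Y=\operatorname{Spec}V$, with projection $q:Y\to X$. The local rings of $Y$ are strictly henselian. So restriction from the étale site of $Y$ to its Zariski site preserves stalks, is exact, and preserves colimits. We regard all sheaves on $Y$ as Zariski sheaves in this way.

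For locally closed $Z\subseteq Y$, let $\mathbb F_{p,Z}$ be the constant sheaf on $Z$ extended by zero. For closed $Z$, let $\mathcal O(Z)$ be its reduced coordinate ring.

Write $M\langle p\rangle$ for the fibre of $p:M\to M$. If $p\in I$, the map $H^i_I(M\langle p\rangle)\to H^i_I(M)[p]$ is surjective. Since $H^i_I(M)$ is $p$-power torsion, we get $\operatorname{depth}_IM\langle p\rangle=\operatorname{depth}_IM$.

**Lemma 4.1.** There is a colimit-preserving functor $\rho:D(Y,\mathbb F_p)\to D(V)$ such that:

* (a) $\rho(\mathbb F_{p,Z})=\mathcal O(Z)\langle p\rangle$, naturally in the closed set $Z$;
* (b) $\rho(D^{\ge0})\subseteq D^{\ge0}$;
* (c) $\rho(\mathcal F_C)\simeq C_{\rm perfd}\langle p\rangle$ for every integral $V$-algebra $C$.

*Proof.* By (P1) and the universal property, $(V/I)_{\rm perfd}$ is the $p$-completion of $V/\sqrt I$. Reduced rings have bounded $p$-power torsion, so
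$$(V/\sqrt I)\langle p\rangle\simeq(V/I)_{\rm perfd}\langle p\rangle.\tag{4.1}$$

For a quasi-compact open $U\subseteq Y$, let $I_U$ be the radical ideal of $Y\setminus U$. Put
$$c(U)=(I_U/pI_U)[-1]\in D(V/p).$$
In $D(V)$ this is $I_U\langle p\rangle$. We have $c(\emptyset)=0$. By (4.1) and descent for closed covers, $c(U\cup U')$ is the pushout of $c(U)\leftarrow c(U\cap U')\to c(U')$. Thus $c$ is a cosheaf.

Since $Y$ is spectral of finite dimension, $D(Y,\mathbb F_p)$ is the category of $D(\mathbb F_p)$-valued sheaves on $Y$ [ClM, §3]. So $c$ extends to a colimit-preserving functor to $D(V/p)$ that sends $\mathbb F_{p,U}$ to $c(U)$. Let $\rho$ be its composite with restriction of scalars to $V$.

(a) This holds by construction if $Y\setminus Z$ is quasi-compact. The general case follows by filtered colimits.

(b) Every sheaf of $\mathbb F_p$-modules on $Y$ is a filtered colimit of constructible sheaves. These are iterated extensions of sheaves $\mathbb F_{p,U\setminus U'}$, with $U'\subseteq U$ quasi-compact open. We have
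$$\rho(\mathbb F_{p,U\setminus U'})=(I_U/I_{U'})\langle p\rangle\in D^{\ge0}.$$
For complexes, use $\mathcal K=\operatorname{colim}_j\tau^{\le j}\mathcal K$.

(c) Consider both sides as functors on finite, finitely presented $V$-algebras $C$. Both satisfy descent for finite closed covers. By (a) and (4.1), they are naturally isomorphic on the full subcategory $\mathcal S_0$ of finitely presented quotients of $V$.

Choose generators $s_1,\dots,s_r$ of $C$. Monic polynomials over $V$ split, so there are relations $\prod_j(s_i-a_{ij})=0$ with $a_{ij}\in V$. The quotients $C/(s_1-a_{1j_1},\dots,s_r-a_{rj_r})$ lie in $\mathcal S_0$ and form a finite closed cover of $\operatorname{Spec}C$.

Every $V$-algebra map from $C$ to an object of $\mathcal S_0$ is surjective. These maps therefore form a covering sieve among the finitely presented closed subschemes of $\operatorname{Spec}C$. By descent, each of our two functors is the right Kan extension of its restriction to $\mathcal S_0$. So they are naturally isomorphic. Filtered colimits give (c) for all integral $C$. ∎

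For $\mathcal K\in D^+(X_{\text{ét}},\mathbb F_p)$, put $\Psi(\mathcal K)=\rho(q^*\mathcal K)$. By (c),
$$\Psi(\mathcal F_B)\simeq E(B)\langle p\rangle\qquad\text{for every integral $A$-algebra }B.\tag{4.2}$$

**Theorem 4.2.** Let $\mathcal K\in D^+(X_{\text{ét}},\mathbb F_p)$. For every prime $Q\ni p$ of $A$,
$$\operatorname{depth}\Psi(\mathcal K)_Q\ \ge\ \delta(\mathcal K)-\dim A/Q.$$
Equality holds for $Q=\mathfrak n$.

*Proof of the inequality.* For $P\in X$, put $\mathcal I_P=\mathcal F_{(A/P)^+}$. By (4.2), Lemma 3.1(2) and (HB),
$$\operatorname{depth}\Psi(\mathcal I_P)_Q\ge\dim A/P-\dim A/Q.\tag{4.3}$$
If $P\not\subseteq Q$, the localization is zero and (4.3) is trivial.

Suppose that $\delta(\mathcal K)\ge a$ and that $\mathcal K$ is supported on a closed set $Z$. We show that $\operatorname{depth}\Psi(\mathcal K)_Q\ge a-\dim A/Q$ by Noetherian induction on $Z$.

Let $P$ be a generic point of $Z$, and let $\iota:\operatorname{Spec}\kappa(P)\to X$ be its inclusion. There is a triangle
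$$\operatorname{colim}_{Z'}R\underline\Gamma_{Z'}\mathcal K\longrightarrow\mathcal K\longrightarrow R\iota_*\iota^*\mathcal K,$$
where $Z'$ runs over the closed subsets of $Z$ not containing $P$. The first term satisfies the desired bound by induction.

At $P$ the stalk and costalk of $\mathcal K$ agree, so $\iota^*\mathcal K\in D^{\ge a-\dim A/P}$. Resolve this complex by Galois modules coinduced from the trivial subgroup. Then $R\iota_*\iota^*\mathcal K$ is represented by a complex in degrees $\ge a-\dim A/P$ whose terms are direct sums of copies of $\mathcal I_P$.

The bounded brutal truncations of this complex satisfy the bound by (4.3). By Lemma 4.1(b), $\Psi$ sends the part in degrees $\ge N$ into $D^{\ge N}$. Taking $N$ large proves the bound for the third term, and hence for $\mathcal K$.

*Proof of the equality.* We may assume that $a=\delta(\mathcal K)$ is finite. Choose $P$ attaining it. Put $s=\dim A/P$ and $j=e_P(\mathcal K)$, so that $a=s+j$.

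Let $\mathcal K'=R\underline\Gamma_{\overline{\{P\}}}\mathcal K$. The inequality, applied to the cone of $\mathcal K'\to\mathcal K$, shows that $H^a_{\mathfrak n}(\Psi\mathcal K')$ injects into $H^a_{\mathfrak n}(\Psi\mathcal K)$. We assume that $H^a_{\mathfrak n}(\Psi\mathcal K')=0$ and derive a contradiction.

*Step 1: a map of modules vanishes.* Choose a prime $P'$ of $A'$ over $P$ with $\dim A'/P'=s$, and a point $y\in Y$ over $P'$. Put
$$Z_1=q^{-1}(\overline{\{P\}}),\qquad Z_2=\overline{\{y\}},\qquad D_i=\mathcal O(Z_i).$$
Thus $D_2=(A'/P')^+$.

The complex $\mathcal L=q^*\mathcal K'$ is supported on $Z_1$, and $H^j(\mathcal L_y)\ne0$. Choose a principal open $U=\operatorname{Spec}V[1/g]$ containing $y$, and a class in $H^j(U,\mathcal L)$ with nonzero germ at $y$. Choose a linear form on $H^j(\mathcal L_y)$ taking this germ to $1$. The skyscraper sheaf at $y$ is $\mathbb F_{p,Z_2}$. So these choices give maps
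$$\mathbb F_{p,U\cap Z_1}\longrightarrow\mathcal L[j]\longrightarrow\mathbb F_{p,Z_2}$$
whose composite is the natural map.

Let $J=\sqrt{gD_1}$. By Lemma 4.1(a), $\rho$ sends this composite to the natural map $J\langle p\rangle\to D_2\langle p\rangle$. By assumption $H^s_{\mathfrak n}(\rho\mathcal L[j])=0$. Writing $H=H^s_{\mathfrak n}(D_2)$, we conclude that
$$H^s_{\mathfrak n}(J)[p]\longrightarrow H[p]\quad\text{is zero.}\tag{4.4}$$

*Step 2: the map $H^s_{\mathfrak n}(D_1)[p]\to H[p]$ is surjective.* The functor $H^s_{\mathfrak n}$ is right exact on $A/P$-modules. This proves the claim if $p\in P$. If $p\notin P$, then $H^s_{\mathfrak n}$ of any $A/P$-module is $p$-divisible. So the surjection $H^s_{\mathfrak n}(D_1)\to H$ has $p$-divisible kernel, and the claim follows.

*Step 3: the contradiction.* Let $r\ge1$, and choose $h\in V$ with $h^r=g$. Multiplication by $h$ on $D_1$ factors through $J$. By (4.4) and Step 2, $h$ kills $H[p]$.

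The module $H[p^r]$ has an $r$-step filtration whose quotients embed in $H[p]$. So $g=h^r$ kills $H[p^r]$. Since $r$ is arbitrary, $gH=0$.

On the other hand, $g$ is nonzero in $D_2$, so $gD_2$ contains a nonzero element of $A'/P'$. Hence $H/gH=H^s_{\mathfrak n}(D_2/gD_2)=0$. Thus $H=0$, contradicting (HB). ∎

## 5. Proof of Theorem A

From now on write $T=\widehat R$ and $B=R^+\otimes_RT$. Choose a surjection $A\to T$ as in §3. By Theorem 4.2 and (4.2), the right side of the formula in Theorem A is
$$\delta(\mathcal F_B)=\operatorname{depth}_{\mathfrak n}E(B).$$

Let $D$ be the $\mathfrak m$-adic completion of $R^+$. It is also the $\mathfrak m$-adic completion of $B$. By (P1), $D$ is perfectoid and is the derived completion of $R^+$. Lemma 3.1(2) gives
$$\operatorname{depth}R^+=\operatorname{depth}_{\mathfrak n}D=\operatorname{depth}_{\mathfrak n}E(D).$$

By (P1) again, the $\mathfrak n$-adic completions of $E(B)$ and $E(D)$ are perfectoid and agree with the derived completions. Every $A$-algebra map from $B$ to an $\mathfrak n$-adically complete ring extends uniquely to $D$. So these two completions corepresent the same functor on $\mathfrak n$-adically complete perfectoid $V$-algebras, and they are isomorphic. Hence $E(B)$ and $E(D)$ have the same $\mathfrak n$-depth. ∎

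Our inductions will use the following localization fact.

**Lemma 5.1.** Let $R$ be any Noetherian local domain, and let $\mathfrak q\subseteq\mathfrak p$ be primes. If $\widehat R$ is equidimensional, so is $\widehat{R_{\mathfrak p}}$. If the formal fibre of $R$ at $\mathfrak q$ is Cohen–Macaulay, lci, or weakly $F$-nilpotent, then the formal fibre of $R_{\mathfrak p}$ at $\mathfrak q$ has the same property.

*Proof.* The first statement is [M, Thm. 31.6].

For the second, choose $P\in\operatorname{Spec}T$ over $\mathfrak p$. The map $T_P\to\widehat{T_P}$ is regular, and $\widehat{R_{\mathfrak p}}\to\widehat{T_P}$ is faithfully flat. So it suffices that each property ascends along regular maps and descends along faithfully flat maps. This is standard for the first two (see [A1] for lci).

For weak $F$-nilpotence, let $O\to O'$ be flat and local, with Cohen–Macaulay closed fibre of dimension $r$. By (2.1),
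$$\operatorname{depth}O'_{\rm perf}\ge\operatorname{depth}(O_{\rm perf}\otimes_OO')=\operatorname{depth}O_{\rm perf}+r.$$
This gives ascent. For descent, localize so that the closed fibre has dimension zero, and use faithful flatness of $O_{\rm perf}\to O'_{\rm perf}$. ∎

## 6. Characteristic $p$

Suppose $R$ has characteristic $p$. Then $B_{\rm perf}=R^+\otimes_{R_{\rm perf}}T_{\rm perf}$. If $P\cap R=0$, the ring $(B_{\rm perf})_P$ is obtained from $(T_P)_{\rm perf}$ by extension of a ground field. Hence
$$\operatorname{depth}(B_{\rm perf})_P=\operatorname{depth}(T_P)_{\rm perf}\qquad\text{if }P\cap R=0.\tag{6.1}$$

*Proof of Theorem B(1).* We have already seen that $T$ is equidimensional. By Lemma 3.1(2), the ring $E(B)=E(B_{\rm perf})$ is faithfully flat over $B_{\rm perf}$. Theorem A gives $\delta(\mathcal F_B)=d$. So Theorem 4.2 gives
$$\operatorname{depth}(B_{\rm perf})_P\ge d-\dim T/P=\operatorname{ht}P$$
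for all $P$. By (6.1), the generic formal fibre is weakly $F$-nilpotent.

Given $\mathfrak p\in\operatorname{Spec}R$, choose $P$ minimal over $\mathfrak pT$. The map $R^+_{\mathfrak p}\to(B_{\rm perf})_P$ is faithfully flat, so $\operatorname{depth}R^+_{\mathfrak p}\ge\operatorname{ht}P=\operatorname{ht}\mathfrak p$. ∎

*Proof of Theorem B(2).* We use induction on $d$, the case $d=0$ being trivial. By Lemma 5.1, $\operatorname{depth}R^+_{\mathfrak p}=\operatorname{ht}\mathfrak p$ for $\mathfrak p\ne\mathfrak m$. By Theorem A and (2.2), it remains to show that $e(P)\ge\operatorname{ht}P$ for nonmaximal $P$.

The Artin–Schreier sequence on $\operatorname{Spec}(B_{\rm perf}\otimes_TT_P^{sh})$ gives
$$e(P)\ge\operatorname{depth}(B_{\rm perf})_P.$$
Put $\mathfrak p=P\cap R$. If $\mathfrak p=0$, the right side is $\operatorname{ht}P$ by (6.1). Otherwise, by (2.1), it is at least
$$\operatorname{depth}B_P=\operatorname{ht}\mathfrak p+\dim T_P/\mathfrak pT_P=\operatorname{ht}P.\qquad∎$$

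## 7. Mixed characteristic

**Lemma 7.1.** Let $S_0\to S$ be a flat local map of complete Noetherian local $\mathbb Q$-algebras. Assume that its closed fibre is a complete intersection of dimension $r$. Then every étale $\mathbb F_p$-sheaf $\mathcal F$ on $\operatorname{Spec}S_0$ satisfies
$$\delta(\mathcal F|_S)\ge\delta(\mathcal F)+r.$$

*Proof.* We use four standard theorems for excellent schemes on which $p$ is invertible: regular base change, absolute purity, duality for constructible complexes, and the affine Lefschetz theorem [ILO, Exposés XIV–XVII].

Choose compatible coefficient fields $k_0\subseteq k_1$ of $S_0$ and $S$, and a surjection
$$S_1=(S_0\widehat\otimes_{k_0}k_1)[[z_1,\dots,z_{r+c}]]\longrightarrow S.$$
On closed fibres the kernel has $c$ generators. By flatness and Nakayama's lemma, so does the kernel itself. The map $S_0\to S_1$ is regular, being a base change of a map $k_0[[u]]\to k_1[[u,z]]$.

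*Step 1: $\delta(\mathcal F|_{S_1})\ge\delta(\mathcal F)+r+c$.* Let $Q\in\operatorname{Spec}S_1$ lie over $\mathfrak q$. Let $b$ be the dimension of the regular local ring $(S_1/\mathfrak qS_1)_Q$. Regular base change, followed by purity on this ring, gives
$$e_Q(\mathcal F|_{S_1})=e_{\mathfrak q}(\mathcal F)+2b.$$
The domain $S_0/\mathfrak q$ is finite and torsion-free over a power series ring $k_0[[v]]$. So $S_1/\mathfrak qS_1$ is finite and torsion-free over $k_1[[v,z]]$, and hence equidimensional. Therefore
$$b+\dim S_1/Q=\dim S_0/\mathfrak q+r+c.$$
The two displayed formulas prove Step 1.

*Step 2: restriction to the zero set of one element lowers $\delta$ by at most one.* Let $\mathcal G$ be a sheaf on the spectrum of a complete Noetherian local $\mathbb Q$-algebra, with $\delta(\mathcal G)\ge a$. Let $i$ and $j$ be the inclusions of the zero set and of its affine complement. By the triangle $j_!j^*\mathcal G\to\mathcal G\to i_*i^*\mathcal G$, it suffices to show that $\delta(j_!j^*\mathcal G)\ge a$.

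For constructible complexes, $\delta\ge a$ is the perverse condition ${}^pD^{\ge a}$. The functor $j_!j^*$ preserves this condition, by the dual of the affine Lefschetz theorem.

In general, write $\mathcal G=\operatorname{colim}\mathcal G_\lambda$ as a filtered colimit of constructible sheaves. Costalks commute with filtered colimits that are uniformly bounded below. So it is enough to show that
$$\mathcal G\longrightarrow\operatorname{colim}{}^p\tau^{\ge a}\mathcal G_\lambda$$
is an isomorphism. Its fibre $\mathcal N=\operatorname{colim}{}^p\tau^{<a}\mathcal G_\lambda$ has $\delta\ge a$. Its stalk at any point $x$ lies in degrees $<a-\dim\overline{\{x\}}$. If the stalks vanish at all proper generizations of $x$, then the stalk and costalk at $x$ agree, so both vanish. Induction on height gives $\mathcal N=0$.

Applying Step 2 $c$ times proves the lemma. ∎

*Proof of Theorem C(1).* We prove the following by induction on $d$, now allowing residue characteristic $0$ as well as $p$:

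> If $R$ is a Noetherian local domain with equidimensional completion and lci formal fibres, then $\delta(\mathcal F_{R^+\otimes\widehat R})\ge d$.

By Theorem A and Lemma 5.1, this implies (CM).

The case $d=0$ is trivial. For $d>0$, by (2.2), we must show that $e(P)\ge\operatorname{ht}P$ for each nonmaximal $P\in\operatorname{Spec}T$. Put
$$\mathfrak p=P\cap R,\qquad S=\widehat{T_P},\qquad B'=R^+_{\mathfrak p}\otimes_{R_{\mathfrak p}}S.$$
The map $R_{\mathfrak p}\to S$ is flat with lci fibres, and its closed fibre has dimension $r=\operatorname{ht}P-\operatorname{ht}\mathfrak p$. By Lemma 5.1, the induction hypothesis applies to $R_{\mathfrak p}$.

By excision, $e(P)$ is the least nonzero degree of the costalk of $\mathcal F_{B'}$ at the closed point of $\operatorname{Spec}S$. So it suffices to prove that $\delta(\mathcal F_{B'})\ge\operatorname{ht}\mathfrak p+r$.

If $p\notin\mathfrak p$, this follows from Lemma 7.1 applied to $\widehat{R_{\mathfrak p}}\to S$.

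Suppose $p\in\mathfrak p$. Theorem A gives $\operatorname{depth}R^+_{\mathfrak p}=\operatorname{ht}\mathfrak p$. So $\operatorname{depth}_SB'=\operatorname{ht}\mathfrak p+r$ by (2.1).

A flat map of Noetherian rings with lci fibres has cotangent complex of Tor-amplitude in $[-1,0]$ [A2, §1]. Thus $R^+_{\mathfrak p}\to B'$ is flat with cotangent complex of this amplitude. It follows that the $p$-completion of $B'$ is quasisyntomic.

Choose a surjection $A\to S$ as in §3. The ring $(B'\otimes_AA_\infty)/p$ is a quotient of $(R^+_{\mathfrak p}/p)\otimes_{\mathbb F_p}(A_\infty/p)$, so its Frobenius is surjective. Theorem 4.2 and Lemma 3.1(1) now give
$$\delta(\mathcal F_{B'})=\operatorname{depth}_{\mathfrak n}E(B')\ge\operatorname{depth}_SB'=\operatorname{ht}\mathfrak p+r.\qquad∎$$

*Proof of Theorem C(2).* Assume $d>0$. The ring $R$ is universally catenary, so $T$ is equidimensional [M, Thm. 31.7].

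Let $(x,y)\subset R$ be an ideal of height two. By the dimension formula it has height two in every finite extension domain $R'$. Ratliff's theorem [SH, Thm. 5.4.1] says that $xR':y$ lies in the integral closure of $xR'$, hence in $xR^+$. So $x,y$ is a regular sequence on $R^+$, and
$$\operatorname{depth}R^+_{\mathfrak p}\ge\min(2,\operatorname{ht}\mathfrak p)\quad\text{for all }\mathfrak p.$$

The formal fibres are Cohen–Macaulay. By (2.1), the ring $C=R^+\otimes_RT_P^{sh}$ therefore has $P$-depth at least $\min(2,\operatorname{ht}P)$.

Let $U\subset\operatorname{Spec}C$ be the complement of the closed set defined by $P$. The map $C\to\Gamma(U,\mathcal O)$ is injective if $\operatorname{ht}P\ge1$, and bijective if $\operatorname{ht}P\ge2$. By considering idempotents, the same holds for $H^0(\operatorname{Spec}C,\mathbb F_p)\to H^0(U,\mathbb F_p)$. Moreover $H^1(\operatorname{Spec}C,\mathbb F_p)=0$, since $C$ is integral over a strictly henselian ring.

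Hence $e(P)\ge\min(2,\operatorname{ht}P)$. For nonmaximal $P$ this gives $e(P)+\dim T/P\ge\min(3,d)$. Theorem A and (2.2) prove the depth bound. For $d\le3$, apply the bound to the localizations of $R$ to get (CM). ∎

## 8. Proof of Theorem D

Write a bar for reduction modulo $p$, and put $\bar d=\dim\bar R$. Property (CM) says that $\operatorname{depth}(R^+/p)_{\mathfrak p}=\dim\bar R_{\mathfrak p}$ for all $\mathfrak p\ni p$.

**Assume (FV).** Let $P\ni p$ be a prime of $T$. Put $\mathfrak p=P\cap R$ and $G=T_P/\mathfrak pT_P$.

By local duality over $T$ and over $T_P$, a map of finite $T$-modules that is zero on $H^i_{\mathfrak m}$ is zero on $H^{i-\dim T/P}_P$ after localization at $P$. Passing to the colimit over the finite extensions of $R$, and using (2.1), we get
$$\operatorname{depth}(R^+/p)_{\mathfrak p}+\operatorname{depth}G\ \ge\ \bar d-\dim T/P\ \ge\ \dim\bar R_{\mathfrak p}+\dim G.$$
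Each depth on the left is at most the corresponding dimension on the right, so both are equal to those dimensions. Thus (CM) holds and the formal fibres of $\bar R$ are Cohen–Macaulay.

**Assume these two conditions.** Then $R$ is universally catenary, so $\bar R$ is a CM quotient by [K]. Both conditions pass to $R_{\mathfrak p}$ for $\mathfrak p\ni p$. We argue by induction on $\bar d$, as in [HL] and [Q].

Fix $R'$ and $i<\bar d$. The Artinian module $H^i_{\mathfrak m}(R'/p)$ has finitely many attached primes, all containing $p$. Apply the induction hypothesis at each nonmaximal one and clear denominators. This gives one finite extension $R'\subseteq R^*\subseteq R^+$ such that
$$H_{\mathfrak p}^{i-\dim R/\mathfrak p}\bigl((R'/p)_{\mathfrak p}\bigr)\longrightarrow H_{\mathfrak p}^{i-\dim R/\mathfrak p}\bigl((R^*/p)_{\mathfrak p}\bigr)$$
is zero for every nonmaximal attached prime $\mathfrak p$.

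By [Q, Prop. 3.1], over a CM quotient this condition implies that the image of $H^i_{\mathfrak m}(R'/p)\to H^i_{\mathfrak m}(R^*/p)$ has finite length. Since $H^i_{\mathfrak m}(R^+/p)=0$, this image dies in a further finite extension. Taking a compositum over all $i<\bar d$ proves (FV).

The two consequences listed in Theorem D follow from Theorem C, Theorem B(2) and [K]. ∎

## 9. The examples

**Lemma 9.1.** Let $T$ be a complete Noetherian local domain with residue field $\mathbb F_p$. Let $P$ be a nonmaximal prime that meets the prime subring in $0$. Then there is a Noetherian local domain $R\subset T$ such that $\widehat R=T$, $P\cap R=0$, and $R/aR=T/aT$ for every nonzero $a\in R$. In particular, all nongeneric formal fibres of $R$ are fields.

*Proof.* Both $T$ and $T/P$ have cardinality $\mathfrak c=2^{\aleph_0}$. Enumerate $T\times(T\setminus P)$ as $(b_\alpha,a_\alpha)_{\alpha<\mathfrak c}$.

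Choose recursively $u_\alpha\in b_\alpha+a_\alpha T$ whose image in $T/P$ is transcendental over the subring generated by the images of the earlier $u_\beta$. This is possible because the image of the coset has cardinality $\mathfrak c$, while fewer than $\mathfrak c$ elements are algebraic over that subring.

Let $K\subset\operatorname{Frac}T$ be the field generated by all the $u_\alpha$, and put $R=K\cap T$. This ring is local, with maximal ideal $R\cap\mathfrak m_T$. The nonzero elements of $K$ are units of $T_P$, so $P\cap R=0$.

For nonzero $a\in R$, the map $R\to T/aT$ is surjective by construction. Its kernel is $aR$, because $K$ is a field. So every proper quotient of $R$ is Noetherian, and hence $R$ is Noetherian.

Finally, a pair $(0,a')$ with $a'\in\mathfrak m_T\setminus P$ produces a nonzero nonunit $a\in R$. The isomorphisms $R/a^nR=T/a^nT$ give $\widehat R=T$. ∎

*Proof of Theorem B(3).* Apply Lemma 9.1 to
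$$T=\mathbb F_p[[s^4,s^3t,st^3,t^4,w]],\qquad P=(s^4,s^3t,st^3,t^4).$$
The normalization $T'=T[s^2t^2]$ is Cohen–Macaulay, and $(T')^p\subseteq T$. So $T_{\rm perf}=T'_{\rm perf}$, and every localization of $T$ is weakly $F$-nilpotent. Thus $R$ satisfies the hypotheses of Theorem B(2).

However, $T'/T\cong T/P$, so $T_P$ has depth $1$ and dimension $2$. This is a local ring of the generic formal fibre. Hence $R$ is not a CM quotient. ∎

*Proof of Theorem C(3).* Put $N=d-1\ge3$ and $m=(N-1)p$. Grade $T'=\mathbb Z_p[[x_1,\dots,x_N]]$ by $\mathbb Z/m$, giving the variables the weights
$$(w_1,\dots,w_N)=(1,\dots,1,1-N).$$
Let $T$ be the part of degree zero. It is the completed $\mathbb Z_p$-algebra of the normal monoid
$$M=\Bigl\{a\in\mathbb N^N:\ \sum w_ia_i\equiv0\pmod m\Bigr\}.$$
Since $\sum w_i=0$, the interior of $M$ is $(1,\dots,1)+M$. By the theorems of Hochster and Danilov–Stanley [BH, Thm. 6.3.5], the algebra of $M$ over any field is normal and Gorenstein. Hence $T$ is a normal Gorenstein domain of dimension $d$.

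Let $P=T\cap(x_1,\dots,x_N)T'$, so that $T/P=\mathbb Z_p$. Take $R$ from Lemma 9.1. By faithful flatness, $R$ is a normal Gorenstein domain of dimension $d$.

Put $O=T_P^{sh}$ and $O'=T'\otimes_TO$. The ring $O'$ is regular local, with parameters $x_1,\dots,x_N$. The group $\mu_m(O)$ acts on it through the grading, with invariant ring $O$.

A nonmaximal prime of $O'$ omits some $x_i$. So every $\zeta$ in its inertia group satisfies $\zeta^{w_i}=1$, and therefore lies in $\mu_{N-1}$. It follows that $\operatorname{Spec}\bigl((O')^{\mu_{N-1}}\bigr)$ restricts to a torsor under $\mu_m/\mu_{N-1}\cong\mathbb Z/p$ over the punctured spectrum $U$ of $O$. This torsor is connected, since $O'$ is a domain. Hence
$$H^2_P(\operatorname{Spec}O,\mathbb F_p)=H^1(U,\mathbb F_p)\ne0.$$

Since $P\cap R=0$, the ring $O$ contains $K=\operatorname{Frac}R$. Being strictly henselian of equal characteristic zero, it contains an algebraic closure of $K$. So the map
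$$O\longrightarrow R^+\otimes_RO=\overline K\otimes_KO$$
has a retraction, and $e(P)\le2$.

Theorem A now gives $\operatorname{depth}R^+\le2+\dim T/P=3$. Equality follows from Theorem C(2). ∎

In this example $H^2_{\mathfrak m}(R^+/p)\neq0$, although $R/pR$ is a complete Gorenstein ring of dimension $d-1\geq 3$. The $p$-adic and $\mathfrak m$-adic completions of $R^+$ have the same local cohomology as $R^+$, so neither is Cohen–Macaulay.
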